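\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[left=3.5cm,right=3.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\G}{\mathbb{G}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\wG}{\widehat{\mathbb{G}}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\ovot}{\mathbin{\overline{\otimes}}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\Fix}{\operatorname{Fix}}
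\newcommand{\Roe}{\operatorname{Roe}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\Di}{\hfill$\Diamond$}

\title{Exactness and amenable boundary actions of discrete quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that a discrete quantum group is exact if and only if it acts topologically amenably on its Furstenberg boundary, if and only if it has a boundary action with nuclear reduced crossed product. No unimodularity is assumed. Thus the reduced $C^*$-algebra of a compact quantum group is exact precisely when a nuclear $C^*$-algebra lies between it and its equivariant injective envelope. The same construction shows that every compact quantum group with commutative fusion rules has an exact reduced $C^*$-algebra.
\end{abstract}

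\section{Introduction}

A discrete group $\Gamma$ is exact precisely when its uniform Roe algebra is nuclear, and precisely when it acts amenably on some compact space \cite{HR00,GK02,Oz00,AD02}. Kalantar and Kennedy \cite{KK17} showed that this space can be taken to be the Furstenberg boundary $\partial_F\Gamma$. For reduced group $C^*$-algebras, this confirmed Ozawa's conjecture \cite{Oz07} that a nuclear $C^*$-algebra lies between any separable exact $C^*$-algebra and its injective envelope.

Let $\G$ be a compact quantum group with discrete dual $\wG$. One direction of this theory was extended to $\wG$ by Vaes and Vergnioux \cite{VV07}. They proved exactness of the free orthogonal quantum groups by constructing an amenable action on a nuclear boundary. The Furstenberg boundary $C(\partial_F\wG)$ was later defined in \cite{KKSV22}, and De Ro and Hataishi \cite{DH24} identified $C(\partial_F\wG)\rtimes_r\wG$ with the equivariant injective envelope $I_\G^{C^*}(C_r(\G))$. To our knowledge, it has remained open whether exactness always comes from an action with nuclear crossed product, let alone from a boundary action. We show that it does.

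The classical proof meets two obstacles. First, the usual way of turning completely positive maps into multipliers needs a tracial Haar state. Second, and more seriously, the coefficient algebras are no longer commutative. The algebra $\mathscr{L}^\infty(\wG)$ is not exact unless the irreducible representations of $\G$ have bounded dimension, and the injective $C^*$-algebra $C(\partial_F\wG)$ cannot be expected to be exact either. So one has to find a smaller boundary that is nuclear and still carries an amenable action. We obtain it by letting $\G$ act on itself from both sides.

The paper is organised as follows. \emph{Section 2} collects notation and the facts on equivariant injectivity that we need.

In \emph{Section 3}, we define topological amenability of a $\wG$-action by means of finitely supported completely positive multipliers on the crossed product (Definition \ref{defamenable}). We show that $C_r(\G)$ is exact if and only if the action on every $\wG$-injective $C^*$-algebra is topologically amenable (Theorem \ref{injective amenable}).

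In \emph{Section 4}, we consider the two-sided translation action of $\KK=\G^{\mathrm{op}}\times\G$. The operators on $L^2(\G)$ that are regular for this action form a quantum uniform Roe algebra $\Roe(\wG)$. The key result, which does not require exactness, compares the two-sided and one-sided injective envelopes:

\textbf{Theorem \ref{multiplicative}.} \textit{There is exactly one $\G$-equivariant ucp map $I_\KK^{C^*}(C_r(\G))\to I_\G^{C^*}(C_r(\G))$ that is the identity on $C_r(\G)$, and it is a $*$-homomorphism.}

The image of this map is the crossed product of a canonical boundary $B_\G\subseteq C(\partial_F\wG)$. In \emph{Section 5}, we deduce the main result:

\textbf{Theorem \ref{main}.} \textit{For any compact quantum group $\G$, the following are equivalent:
\begin{enumerate}
\item $C_r(\G)$ is exact.
\item $\Roe(\wG)$ is nuclear.
\item The action of $\wG$ on $C(\partial_F\wG)$ is topologically amenable.
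\item $B_\G$ is nuclear and the action of $\wG$ on $B_\G$ is topologically amenable.
\item There is a nuclear $\G$-invariant $C^*$-algebra $N$ with $C_r(\G)\subseteq N\subseteq I_\G^{C^*}(C_r(\G))$.
\end{enumerate}
In that case, one can take $N=B_\G\rtimes_r\wG$.}

The implication $(1)\implies(5)$ is the equivariant form of Ozawa's conjecture for $C_r(\G)$. If $\G$ is of Kac type, then $N$ also lies in the ordinary injective envelope (Corollary \ref{Kac}).

In \emph{Section 6}, we use the two-sided envelope to derive exactness from the fusion rules:

\textbf{Theorem \ref{fusion}.} \textit{If $\Irr(\G)$ is countable and the fusion rules of $\G$ are weakly amenable, then $C_r(\G)$ is exact. In particular, $C_r(\G)$ is exact for every compact quantum group with commutative fusion rules.}

\section{Preliminaries}

\subsection{Compact quantum groups and their actions}

\textbf{Compact quantum groups.} We follow the notation of \cite{DH24}; see also \cite{NT13}. Throughout, $\G$ is a compact quantum group with Haar state $\varphi_\G$ and GNS-map $\Lambda$, and we view $\OO(\G)\subseteq C_r(\G)\subseteq B(L^2(\G))$. On $\OO(\G)$ we use Sweedler notation, with counit $\epsilon$ and antipode $S$. The symbols $\odot$, $\otimes$ and $\ovot$ stand for the algebraic, minimal and Fubini tensor products. Unital completely positive and unital completely isometric are abbreviated to ucp and uci.

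For $\pi\in\Irr(\G)$, let $d_\pi$ be its quantum dimension, $u^\pi_{ij}$ its matrix coefficients in an orthonormal basis, and $\OO_\pi$ their linear span. The spaces $\Lambda(\OO_\pi)$ are mutually orthogonal, and
\begin{equation}\label{orth}
\varphi_\G(U_\pi(\xi,\eta)^*U_\pi(\xi',\eta'))=d_\pi^{-1}\langle\xi',Q_\pi^{1/2}\xi\rangle\langle\eta,\eta'\rangle .
\end{equation}
The unitary $V$ given by $V(\Lambda(a)\otimes\zeta)=\Lambda(a_{(1)})\otimes a_{(2)}\zeta$ extends the comultiplication to $B(L^2(\G))$ through $\Delta(x)=V(x\otimes1)V^*$.

\textbf{Actions.} A \emph{$\G$-$C^*$-operator system} is an operator system $X$ with a uci coaction $\delta:X\to X\otimes C_r(\G)$ satisfying the Podle\'s condition. It is a \emph{$\G$-$C^*$-algebra} if $X$ is a unital $C^*$-algebra and $\delta$ is a $*$-homomorphism. The algebraic core $X_{\alg}=\{x:\delta(x)\in X\odot\OO(\G)\}$ is dense in $X$. The map $E=(\id\otimes\varphi_\G)\delta$ is a faithful ucp projection onto the fixed points $\Fix(X)$. A unital $C^*$-subalgebra of a $\G$-$C^*$-algebra is \emph{invariant} if it is the closure of a subcomodule of the algebraic core.

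By the orthogonality relations, there are $\omega_{ij}^\pi\in C_r(\G)^*$ with $\omega^\pi_{ij}(u^\chi_{kl})=\delta_{\pi\chi}\delta_{ik}\delta_{jl}$. The maps $P^\pi_{ij}=(\id\otimes\omega^\pi_{ij})\delta$ are completely bounded, commute with equivariant maps, and satisfy
\begin{equation}\label{rows}
\delta(P^\pi_{ij}(x))=\sum_kP^\pi_{kj}(x)\otimes u^\pi_{ki},\qquad x\in X.
\end{equation}
The projection onto the spectral subspace $X_\pi$ is $E_\pi=\sum_jP^\pi_{jj}$. For a finite set $F\subseteq\Irr(\G)$, put $E_F=\sum_{\pi\in F}E_\pi$.

\textbf{Equivariant injectivity.} A $\G$-$C^*$-operator system is \emph{$\G$-$C^*$-injective} if equivariant ucp maps into it extend along equivariant uci maps. We use two facts, valid for every compact quantum group.

\begin{enumerate}
\item[(I1)] Let $U$ be a unitary representation of $\G$ on $\Hs$, and let $\RR(B(\Hs),\Ad U)$ be the norm closure of $\{x:U(x\otimes1)U^*\in B(\Hs)\odot\OO(\G)\}$. This $\G$-$C^*$-algebra is $\G$-$C^*$-injective. Indeed, any ucp extension $\Theta$ can be replaced by the equivariant extension $z\mapsto(\id\otimes\varphi_\G)(U^*(\Theta\otimes\id)(\delta(z))U)$. See \cite[Lemma 2.10]{HHN22} and \cite[Lemma 3.12]{DH24}.
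\item[(I2)] Every $X$ has an injective envelope $I_\G^{C^*}(X)\supseteq X$. It is $\G$-$C^*$-injective and \emph{rigid}: the identity is its only equivariant ucp self-map that fixes $X$ pointwise \cite[Section 5]{DH24}. Consequently, an equivariant ucp map on $I_\G^{C^*}(X)$ that is uci on $X$ has a ucp left inverse.
\end{enumerate}

\subsection{Actions of discrete quantum groups}

A \emph{$\wG$-$C^*$-algebra} is a unital $C^*$-algebra $B$ with an action of $\wG$ in the sense of \cite{DH24}. We write $\rhd$ for the associated $\OO(\G)$-module structure. The reduced crossed product $B\rtimes_r\wG$ contains copies of $B$ and $C_r(\G)$, and it is the closure of $B\,\OO(\G)$. These copies satisfy $gb=(g_{(1)}\rhd b)g_{(2)}$. The dual action $\delta(bg)=bg_{(1)}\otimes g_{(2)}$ makes $B\rtimes_r\wG$ a $\G$-$C^*$-algebra with fixed point algebra $B$.

The Furstenberg boundary $C(\partial_F\wG)$ is the $\wG$-injective envelope of $\mathbb{C}$. The \emph{$\wG$-boundaries} are its unital $\wG$-invariant $C^*$-subalgebras \cite{KKSV22}. We need the following results from \cite[Theorems 4.3 and 5.5]{DH24}:
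\begin{enumerate}
\item[(I3)] $B$ is $\wG$-injective if and only if $B\rtimes_r\wG$ is $\G$-$C^*$-injective. Moreover,
$$I_\G^{C^*}(C_r(\G))=C(\partial_F\wG)\rtimes_r\wG.$$
\end{enumerate}

The next lemma is a form of the fundamental theorem of Hopf modules.

\begin{lma}\label{Hopf}
Let $D$ be a $\G$-$C^*$-algebra containing $(C_r(\G),\Delta)$ as an invariant subalgebra. For $x\in D$ and $\pi\in\Irr(\G)$, we have
$$E_\pi(x)=\sum_{j,k}b_{jk}u^\pi_{kj},\qquad\text{where}\quad b_{jk}:=\sum_iP^\pi_{ij}(x)(u^\pi_{ki})^*\in\Fix(D).$$
In particular, if $C$ is a $\wG$-$C^*$-algebra, then every invariant $C^*$-algebra $N$ with $C_r(\G)\subseteq N\subseteq C\rtimes_r\wG$ equals $B\rtimes_r\wG$, where $B=\Fix(N)$ is a $\wG$-invariant subalgebra of $C$.
\end{lma}
\begin{proof}
By \eqref{rows} and unitarity of $U_\pi$,
$$\delta(b_{jk})=\sum_{i,l,m}P^\pi_{lj}(x)(u^\pi_{km})^*\otimes u^\pi_{li}(u^\pi_{mi})^*=b_{jk}\otimes1,$$
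and $\sum_{j,k}b_{jk}u^\pi_{kj}=\sum_jP^\pi_{jj}(x)$. Applied to $N$, this shows that $B\,\OO(\G)$ is dense in $N$. Finally, $g\rhd b=g_{(1)}bS(g_{(2)})\in N\cap C=B$ for $b\in B$ and $g\in\OO(\G)$.
\end{proof}

\section{Topologically amenable actions}

An equivariant ucp map $m$ between $\G$-$C^*$-operator systems is \emph{finitely supported} if $m=m\circ E_F$ for some finite set $F\subseteq\Irr(\G)$.

\begin{defn}\label{defamenable}
A $\G$-$C^*$-operator system $X$ is finitely approximable if there is a net of finitely supported equivariant ucp maps $m_i:X\to X$ that are the identity on $\Fix(X)$ and satisfy $\|m_i(x)-x\|\to0$ for all $x\in X$.

The action on a $\wG$-$C^*$-algebra $B$ is topologically amenable if $B\rtimes_r\wG$ is finitely approximable.
\end{defn}

If $X$ is a $\G$-$C^*$-algebra, then $\Fix(X)$ lies in the multiplicative domain of $m_i$. So $m_i$ is a $\Fix(X)$-bimodule map.

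\begin{ex}
Let $\G=\widehat\Gamma$ for a discrete group $\Gamma$. The maps in question on $B\rtimes_r\Gamma$ are those of the form $b\lambda_g\mapsto bk(g)\lambda_g$, where $k:\Gamma\to Z(B)$ is a finitely supported function of positive type with $k(e)=1$. For commutative $B$, we therefore recover the usual topological amenability \cite{AD87}, \cite[Section 4.4]{BO08}.\Di
\end{ex}

\begin{rem}
This is a norm condition. It should not be confused with amenability in the sense of \cite{DD24}, which asks for an equivariant conditional expectation and holds for $\mathscr{L}^\infty(\wG)$ whether or not $\wG$ is exact. Related $C^*$-algebraic conditions appear in \cite{VV07} and in the recent preprint \cite{QAP26}, and we do not prove that they are equivalent to ours. Conditions (1), (2) and (5) of Theorem \ref{main} involve no definition of amenability.\Di
\end{rem}

Our definition has the consequences that one expects. The proof follows the pattern of Exel's results on Fell bundles with the approximation property \cite{Ex17}.

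\begin{prop}\label{nuclear}
Let $D$ be a finitely approximable $\G$-$C^*$-algebra.
\begin{enumerate}
\item If $\Fix(D)$ is nuclear, then $D$ is nuclear.
\item Every unital $*$-representation of $D_{\alg}$ extends to $D$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $(m_i)$ be as in Definition \ref{defamenable}.

(1) Let $C$ be a unital $C^*$-algebra. Fix $\pi\in\Irr(\G)$ and $x\in D\odot C$, and put $x_{kj}=(P^\pi_{kj}\odot\id)(x)$. By \eqref{rows}, the element $\sum_kx_{kj}x_{kj}^*$ lies in $\Fix(D)\odot C$, which has only one $C^*$-norm. Computing $\|\cdot\|_{\max}$ in $D\otimes_{\max}C$, we get
$$\|x_{jj}\|_{\max}^2\le\Big\|\sum_kx_{kj}x_{kj}^*\Big\|_{\max}=\Big\|\sum_kx_{kj}x_{kj}^*\Big\|_{\min}\le\sum_k\|P^\pi_{kj}\|_{cb}^2\,\|x\|_{\min}^2 .$$
So $E_F\odot\id$ extends to a bounded map $D\otimes C\to D\otimes_{\max}C$ for each finite $F$. Since $m_i=m_i\circ E_F$ for some $F$, the ucp map $m_i\otimes_{\max}\id$ vanishes on the kernel of $D\otimes_{\max}C\to D\otimes C$. These maps converge pointwise to the identity, so the kernel is zero.

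(2) Let $\rho$ be a unital $*$-representation of $D_{\alg}$. It is contractive on the $C^*$-algebra $\Fix(D)$, so the estimate above shows that each $\rho\circ E_F$ is bounded on $D$. Hence $\rho\circ m_i$ is bounded, and $\rho(m_i(x))\to\rho(x)$ for $x\in D_{\alg}$. It remains to show that $\rho\circ m_i$ is positive, since it is then contractive.

Let $x\in D_{\alg}$. By \eqref{rows}, $x$ lies in the span of elements $r_1,\dots,r_n$ with $\delta(r_t)=\sum_sr_s\otimes U_{st}$ for some unitary representation $U$. The positive matrix $y=[m_i(r_s^*r_t)]_{s,t}$ belongs to
$$\{z\in M_n(D):(\id\otimes\delta)(z)=U_{13}^*z_{12}U_{13}\}.$$
This set is a $C^*$-subalgebra of $M_n(D)$ contained in $M_n(D_{\alg})$. So $y^{1/2}\in M_n(D_{\alg})$, and therefore $(\id\otimes\rho)(y)\ge0$. It follows that $\rho(m_i(x^*x))\ge0$, and we conclude by continuity.
\end{proof}

In particular, the full and reduced crossed products of a topologically amenable action coincide, and they are nuclear if the coefficient algebra is.

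We now make the approximations provided by exactness equivariant. For a discrete group, this step corresponds to the construction of positive definite kernels in \cite{Oz00}. No trace is needed, because the maps are allowed to take values in $B(L^2(\G))$.

\begin{prop}\label{theta}
If $C_r(\G)$ is exact, there is a net of finitely supported equivariant ucp maps $\theta_i:C_r(\G)\to\RR(B(L^2(\G)),\Ad V)$ with $\|\theta_i(a)-a\|\to0$ for all $a\in C_r(\G)$.
\end{prop}
\begin{proof}
By Kirchberg's theorem \cite[Theorem 3.9.1]{BO08}, the inclusion $C_r(\G)\subseteq B(L^2(\G))$ is a point-norm limit of compositions of ucp maps $C_r(\G)\to M_n\to B(L^2(\G))$.

Completely positive maps $C_r(\G)\to M_n$ correspond to positive functionals on $M_n(C_r(\G))$. Each such functional is a weak$^*$ limit of finite sums of vector functionals with vectors in $\Lambda(\OO(\G))^n$. After normalising, we may therefore assume that the first map has the form $a\mapsto\sum_kR_k^*aR_k$, for finitely many linear maps $R_k:\mathbb{C}^n\to\Lambda(\OO(\G))$. Such a map vanishes on all but finitely many $\OO_\pi$, because $\varphi_\G(\OO_\chi^*\OO_\pi\OO_\kappa)\neq0$ forces $\pi\subseteq\chi\boxtimes\overline\kappa$. We obtain ucp maps $\vartheta_i:C_r(\G)\to B(L^2(\G))$ that converge to the inclusion, each of which vanishes on all but finitely many $\OO_\pi$.

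Consider the isometry
$$T:L^2(\G)\to L^2(\G)\otimes L^2(\G):\Lambda(a)\mapsto\Lambda(a_{(1)})\otimes\Lambda(a_{(2)}).$$
It satisfies $Ta=\Delta(a)T$ for $a\in C_r(\G)$, and $(T\otimes1)V=V_{23}(T\otimes1)$ by coassociativity. Define the ucp maps
$$\theta_i(a)=T^*(\vartheta_i\otimes\id)(\Delta(a))T,\qquad a\in C_r(\G).$$
Then $\theta_i$ vanishes on $\OO_\pi$ whenever $\vartheta_i$ does, and $\theta_i(a)\to T^*\Delta(a)T=a$ in norm. For $a\in\OO(\G)$,
\begin{align*}
V(\theta_i(a)\otimes1)V^*&=(T^*\otimes1)V_{23}(\vartheta_i(a_{(1)})\otimes a_{(2)}\otimes1)V_{23}^*(T\otimes1)\\
&=(T^*\otimes1)(\vartheta_i(a_{(1)})\otimes a_{(2)}\otimes a_{(3)})(T\otimes1)=\theta_i(a_{(1)})\otimes a_{(2)}.
\end{align*}
So $\theta_i$ is equivariant and has the required range.
\end{proof}

\begin{lma}\label{retract}
Assume that $C_r(\G)$ is exact, and let $(X,\delta)$ be a $\G$-$C^*$-operator system. Let $\G$ act on the second leg of $X\otimes\RR(B(L^2(\G)),\Ad V)$. If
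$$\delta:X\to X\otimes\RR(B(L^2(\G)),\Ad V)$$
has an equivariant ucp left inverse $\Phi$, then $X$ is finitely approximable.
\end{lma}
\begin{proof}
The maps $m_i=\Phi\circ(\id\otimes\theta_i)\circ\delta$ are equivariant and ucp, and they converge to $\Phi\circ\delta=\id$. They are finitely supported because $\delta(X_\pi)\subseteq X\odot\OO_\pi$. If $x\in\Fix(X)$, then $m_i(x)=\Phi(x\otimes1)=x$.
\end{proof}

\begin{thm}\label{injective amenable}
The following statements are equivalent:
\begin{enumerate}
\item $C_r(\G)$ is exact.
\item Every $\G$-$C^*$-injective operator system is finitely approximable.
\item The action on every $\wG$-injective $C^*$-algebra is topologically amenable.
\item $\wG$ has a topologically amenable action on some non-zero unital $C^*$-algebra.
\end{enumerate}
\end{thm}
\begin{proof}
Lemma \ref{retract} gives $(1)\implies(2)$, and (I3) gives $(2)\implies(3)$. For $(3)\implies(4)$, take $C(\partial_F\wG)$.

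$(4)\implies(1)$ Let $D$ be the crossed product and $(m_i)$ an approximating net. The restrictions of the $m_i$ to $C_r(\G)$ have finite rank. Let $I$ be an ideal of a $C^*$-algebra $C$, and let $x$ be in the kernel of $C_r(\G)\otimes C\to C_r(\G)\otimes(C/I)$. All slices $(\omega\otimes\id)(x)$ lie in $I$, so $(m_i\otimes\id)(x)\in D\otimes I$. Hence $x\in D\otimes I$. If $(e_\lambda)$ is an approximate unit of $I$, then $x=\lim_\lambda x(1\otimes e_\lambda)\in C_r(\G)\otimes I$.
\end{proof}

\section{The two-sided injective envelope}

By Theorem \ref{injective amenable} and Proposition \ref{nuclear}, exactness turns equivariant injectivity into nuclearity, provided that the fixed point algebra is nuclear. In this section, we make the fixed point algebra commutative by enlarging the acting quantum group, and then we return to $\G$.

Let $\KK=\G^{\mathrm{op}}\times\G$, where $\G^{\mathrm{op}}$ has the flipped comultiplication. Then $C_r(\KK)=C_r(\G)\otimes C_r(\G)$. A $\KK$-$C^*$-action on $X$ is the same as a pair of commuting $\G$-$C^*$-actions
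$$\delta_l:X\to C_r(\G)\otimes X,\qquad\delta_r:X\to X\otimes C_r(\G),$$
and a map is $\KK$-equivariant if and only if it is equivariant for both. When we regard such an $X$ as a $\G$-$C^*$-operator system, we use $\delta_r$. On $C_r(\G)$ we take $\delta_l=\delta_r=\Delta$. This action is implemented by the unitary representation $Z$ of $\KK$ on $L^2(\G)$ given by
$$Z(\Lambda(a)\otimes\zeta)=\Lambda(a_{(2)})\otimes(a_{(1)}\otimes a_{(3)})\zeta,\qquad a\in\OO(\G),\ \zeta\in L^2(\KK).$$

\begin{defn}
The uniform Roe algebra of $\wG$ is $\Roe(\wG):=\RR(B(L^2(\G)),\Ad Z)$.
\end{defn}

It contains $C_r(\G)$, and it is $\KK$-$C^*$-injective by (I1). The subrepresentations $\Lambda(\OO_\pi)$ of $Z$ are irreducible and pairwise inequivalent. Writing $p_\pi$ for the projection onto $\Lambda(\OO_\pi)$, we see that the $\KK$-fixed points of $\Roe(\wG)$ form the commutative algebra
\begin{equation}\label{fixed}
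\Big\{\sum_\pi f(\pi)p_\pi:f\in\ell^\infty(\Irr(\G))\Big\}\cong\ell^\infty(\Irr(\G)).
\end{equation}
If $\G=\widehat\Gamma$, then the algebraic core of $\Roe(\wG)$ consists of the operators of finite propagation. So we recover the usual uniform Roe algebra of $\Gamma$.

For the rest of the paper, we write
$$\NN:=I_\KK^{C^*}(C_r(\G)),\qquad J:=I_\G^{C^*}(C_r(\G))=C(\partial_F\wG)\rtimes_r\wG .$$
The use of $\NN$ is inspired by the Furstenberg--Hamana boundary of the Drinfeld double, constructed in \cite{HHN22}.

\begin{lma}\label{envelope}
There are $\KK$-equivariant ucp maps $j:\NN\to\Roe(\wG)$ and $r:\Roe(\wG)\to\NN$ that fix $C_r(\G)$ pointwise and satisfy $r\circ j=\id$. The operator system $\NN$ is a $\KK$-$C^*$-algebra containing $C_r(\G)$ as a subalgebra, and its $\KK$-fixed point algebra is commutative.
\end{lma}
\begin{proof}
The maps exist because both objects are $\KK$-$C^*$-injective, and $r\circ j=\id$ by rigidity. So $\NN$ is identified with the range of the equivariant ucp idempotent $q=j\circ r$. By the Choi--Effros theorem \cite{CE77}, this range is a $C^*$-algebra for the product $(x,y)\mapsto q(xy)$. This product extends that of $C_r(\G)$, and the action is multiplicative for it because $q$ is equivariant. Fixed points commute by \eqref{fixed}.
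\end{proof}

The range of a ucp map on a nuclear $C^*$-algebra need not generate a nuclear, or even an exact, $C^*$-algebra. This is why the next theorem matters. It is modelled on the classical fact that a strongly proximal action remains strongly proximal when restricted to a cocompact subgroup. Here the Drinfeld double plays the role of the ambient group, and $\wG$ that of the subgroup.

\begin{thm}\label{multiplicative}
There is exactly one $\G$-equivariant ucp map $\psi:\NN\to J$ that is the identity on $C_r(\G)$, and it is a $*$-homomorphism.
\end{thm}
\begin{proof}
Such maps exist because $J$ is $\G$-$C^*$-injective. Let $\psi$ be any one of them, and write $\delta$ for the action on $J$.

Make $C_r(\G)\otimes J$ a $\KK$-$C^*$-algebra with left action $\Delta\otimes\id$ and right action $\id\otimes\delta$. The ucp map
$$\widetilde\psi=(\id\otimes\psi)\circ\delta_l:\NN\to C_r(\G)\otimes J$$
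is $\KK$-equivariant, and it restricts to the uci map $\Delta$ on $C_r(\G)$. Since $\NN$ is $\KK$-$C^*$-injective, there is a $\KK$-equivariant ucp map $\sigma:C_r(\G)\otimes J\to\NN$ with $\sigma(\Delta(a))=a$ for $a\in C_r(\G)$. By rigidity, $\sigma\circ\widetilde\psi=\id$.

We claim that $\sigma$ is faithful. The set $\widetilde L=\{z:\sigma(z^*z)=0\}$ is a closed left ideal of $C_r(\G)\otimes J$. It is stable under right multiplication by $\Delta(C_r(\G))$, since this algebra lies in the multiplicative domain of $\sigma$. Put $L=\{x\in J:1\otimes x\in\widetilde L\}$. For $x\in L$ and $g\in\OO(\G)$,
$$1\otimes xg=(S(g_{(1)})\otimes1)(1\otimes x)\Delta(g_{(2)})\in\widetilde L .$$
Hence $L\,C_r(\G)\subseteq L$.

Choose a state $\omega$ on $\NN$, and let $(\rho,\Hs,\xi)$ be the GNS-triple of the state $x\mapsto\omega(\sigma(1\otimes x))$ on $J$. Let $p$ be the projection onto the closure of $\rho(C_r(\G))\xi$. Then $p$ commutes with $\rho(C_r(\G))$. Moreover, $\rho(L)p=0$, because $\rho(L)\xi=0$ and $L\,C_r(\G)\subseteq L$. Define
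$$\gamma:J\to B(p\Hs):x\mapsto p\rho(x)p,\qquad\widetilde\gamma=(\gamma\otimes\id)\circ\delta:J\to B(p\Hs)\otimes C_r(\G).$$
The map $\widetilde\gamma$ is ucp and equivariant for $\id\otimes\Delta$. Its restriction to $C_r(\G)$ is a $*$-homomorphism with $(\id\otimes\varphi_\G)(\widetilde\gamma(a))=\varphi_\G(a)1$. As $\varphi_\G$ is faithful on $C_r(\G)$, this restriction is uci. By (I2), $\widetilde\gamma$ is injective on all of $J$.

Now let $z\in C_r(\G)\otimes J$ be positive with $\sigma(z)=0$, and put $e=(\varphi_\G\otimes E)(z)\in\Fix(J)$. The element $1\otimes e$ is the image of $z$ under the projection onto the $\KK$-fixed points, so $\sigma(1\otimes e)=0$ by equivariance. Thus $e^{1/2}\in L$, and $\widetilde\gamma(e)=\gamma(e)\otimes1=0$. Therefore $e=0$. Since $\varphi_\G\otimes E$ is faithful, $z=0$. This proves the claim.

For $x\in\NN$, two applications of the Schwarz inequality give
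$$0\le\sigma\big(\widetilde\psi(x^*x)-\widetilde\psi(x)^*\widetilde\psi(x)\big)\le x^*x-x^*x=0 .$$
By faithfulness of $\sigma$, we get $\widetilde\psi(x^*x)=\widetilde\psi(x)^*\widetilde\psi(x)$. So $\widetilde\psi$ is a $*$-homomorphism. On the algebraic core of the $\KK$-action we have $\psi=(\epsilon\odot\id)\circ\widetilde\psi$, so $\psi$ is a $*$-homomorphism too.

Finally, the average of two maps as in the statement is again such a map, hence a $*$-homomorphism. Since unital $*$-homomorphisms are extreme among ucp maps, the two maps agree.
\end{proof}

The image $\psi(\NN)$ is an invariant $C^*$-subalgebra of $J$ containing $C_r(\G)$. So Lemma \ref{Hopf} justifies the following definition.

\begin{defn}
We write $B_\G\subseteq C(\partial_F\wG)$ for the $\wG$-boundary determined by $\psi(\NN)=B_\G\rtimes_r\wG$.
\end{defn}

\section{Exactness and boundary actions}

\begin{thm}\label{main}
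For any compact quantum group $\G$, the following are equivalent:
\begin{enumerate}
\item $C_r(\G)$ is exact.
\item $\Roe(\wG)$ is nuclear.
\item The action of $\wG$ on $C(\partial_F\wG)$ is topologically amenable.
\item $B_\G$ is nuclear and the action of $\wG$ on $B_\G$ is topologically amenable.
\item There is a nuclear $\G$-invariant $C^*$-algebra $N$ with $C_r(\G)\subseteq N\subseteq I_\G^{C^*}(C_r(\G))$.
\end{enumerate}
In that case, one can take $N=B_\G\rtimes_r\wG$.
\end{thm}
\begin{proof}
The equivalence $(1)\iff(3)$ is contained in Theorem \ref{injective amenable}. Both $(2)$ and $(5)$ imply $(1)$, because subalgebras of nuclear $C^*$-algebras are exact. Proposition \ref{nuclear} gives $(4)\implies(5)$, with $N=B_\G\rtimes_r\wG$.

$(1)\implies(2)$ The algebra $C_r(\KK)=C_r(\G)\otimes C_r(\G)$ is exact. By Theorem \ref{injective amenable}, applied to $\KK$, the $\KK$-$C^*$-injective algebra $\Roe(\wG)$ is finitely approximable. Its fixed point algebra is commutative by \eqref{fixed}, so it is nuclear by Proposition \ref{nuclear}.

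$(1)\implies(4)$ By Lemma \ref{envelope}, the same argument shows that $\NN$ is nuclear. By Theorem \ref{multiplicative}, $B_\G\rtimes_r\wG$ is a quotient of $\NN$, hence nuclear. So is $B_\G$, being the range of a conditional expectation on it.

It remains to prove topological amenability. Let $\KK$ act on $\NN\otimes\RR(B(L^2(\G)),\Ad V)$ through $\delta_l$ on the first leg and $\Ad V$ on the second. The map $\delta_r$ from $\NN$ into this algebra is $\KK$-equivariant, so it has a $\KK$-equivariant ucp left inverse. By Lemma \ref{retract}, the $\G$-$C^*$-algebra $(\NN,\delta_r)$ is finitely approximable.

Let $m=m\circ E_F$ be one of the approximating maps, and let $x\in\ker\psi$. The ideal $\ker\psi$ is stable under the maps $P^\pi_{ij}$. So Lemma \ref{Hopf} writes $E_F(x)$ as a finite sum $\sum_tb_tg_t$, with $b_t\in\Fix(\NN,\delta_r)\cap\ker\psi$ and $g_t\in\OO(\G)$. Hence
$$m(x)=\sum_tb_t\,m(g_t)\in\ker\psi .$$
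The approximating maps therefore descend to $\psi(\NN)=B_\G\rtimes_r\wG$. The induced maps are ucp, equivariant and finitely supported. They fix $B_\G=\psi(\Fix(\NN,\delta_r))$ pointwise and converge to the identity.
\end{proof}

\begin{cor}
If $\Irr(\G)$ is countable and $C_r(\G)$ is exact, then $\wG$ acts topologically amenably on a separable nuclear $\wG$-boundary.
\end{cor}
\begin{proof}
Let $N=B_\G\rtimes_r\wG$. Since $C_r(\G)$ is separable, we can pick a sequence $(m_n)$ of approximating maps that converges to the identity on $C_r(\G)$. As these are $B_\G$-bimodule maps, the sequence converges on $N$.

Every separable subalgebra of $N$ lies in a separable invariant subalgebra, and also in a separable nuclear subalgebra. Start from $C_r(\G)$ and the spaces $m_n(C_r(\G))$, alternate these two enlargements, and take the closure of the union. The result is a separable, nuclear, invariant subalgebra $N_0\subseteq N$. By Lemma \ref{Hopf}, $N_0=B_0\rtimes_r\wG$ for the separable nuclear boundary $B_0=\Fix(N_0)$. Finally, $m_n(N_0)\subseteq N_0$, since $m_n(bg)=b\,m_n(g)$ for $b\in B_0$ and $g\in\OO(\G)$.
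\end{proof}

In the Kac case, the argument of \cite{Oz07,KK17} places our nuclear algebra inside the ordinary injective envelope $I(C_r(\G))$.

\begin{cor}\label{Kac}
If $\G$ is of Kac type, there are inclusions of $C^*$-algebras
$$C_r(\G)\subseteq B_\G\rtimes_r\wG\subseteq I(C_r(\G)),$$
and the middle one is nuclear if and only if $C_r(\G)$ is exact.
\end{cor}
\begin{proof}
By Theorem \ref{main}, it suffices to embed $J$ in $I(C_r(\G))$ over $C_r(\G)$. The Fubini crossed product $\widetilde J=C(\partial_F\wG)\rtimes_{\mathcal F}\wG$ is an injective operator system \cite[Theorem 4.3]{DH24}. So it is a $C^*$-algebra for the Choi--Effros product, and $J$ is a subalgebra of it. As $\G$ is of Kac type, the canonical faithful conditional expectation $\widetilde E:\widetilde J\to C(\partial_F\wG)$ is $\wG$-equivariant \cite[Section 3.2]{DH24}.

Choose a ucp idempotent $q$ on $\widetilde J$ that fixes $C_r(\G)$ and whose range is a copy of $I(C_r(\G))$. It is $\wG$-equivariant by Arveson's theorem and \cite[Lemma 4.1]{DH24}. By rigidity, $\widetilde E\circ q$ is the identity on $C(\partial_F\wG)$. For a unitary $v\in C(\partial_F\wG)$, we get
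$$\widetilde E\big((v-q(v))^*(v-q(v))\big)=\widetilde E(q(v)^*q(v))-1\le0,$$
so $q(v)=v$. Thus $q$ fixes both $C(\partial_F\wG)$ and $C_r(\G)$ pointwise. By a multiplicative domain argument it fixes $J$, which is therefore a $C^*$-subalgebra of $q(\widetilde J)=I(C_r(\G))$.
\end{proof}

\section{Exactness from the fusion rules}

Put $N_{\chi\pi}^\kappa=\dim\Mor(\kappa,\chi\boxtimes\pi)$. For $\chi\in\Irr(\G)$, consider the Markov operator on $\ell^\infty(\Irr(\G))$ given by
$$(L_\chi f)(\pi)=\sum_\kappa N^\kappa_{\chi\pi}\frac{d_\kappa}{d_\chi d_\pi}f(\kappa).$$
The fusion rules of $\G$ are \emph{weakly amenable} \cite{HI98,NY17} if some state on $\ell^\infty(\Irr(\G))$ is invariant under all $L_\chi$. This is much weaker than amenability of $\wG$. If the fusion rules are commutative, then the $L_\chi$ commute, and the Markov--Kakutani theorem provides an invariant state.

The link between weak amenability and ergodicity of boundaries comes from \cite{NY17,HHN22}. We give a direct proof in our setting.

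\begin{lma}\label{ergodic}
If the fusion rules of $\G$ are weakly amenable, then $\KK$ acts ergodically on $\NN$.
\end{lma}
\begin{proof}
Fix $\pi\in\Irr(\G)$ and consider the multiplication map
$$M:\Lambda(\OO(\G))\odot\Lambda(\OO_{\overline\pi})\to L^2(\G):\Lambda(a)\otimes\Lambda(g)\mapsto\Lambda(ag).$$
Let $M_\kappa$ be its restriction to $\Lambda(\OO_\kappa)\otimes\Lambda(\OO_{\overline\pi})$. This space is spanned by vectors $[\xi,\eta]$ with $\xi,\eta\in\Hs_\kappa\otimes\Hs_{\overline\pi}$, defined sesquilinearly by
$$[\xi_1\otimes\xi_2,\eta_1\otimes\eta_2]=\Lambda(U_\kappa(\xi_1,\eta_1))\otimes\Lambda(U_{\overline\pi}(\xi_2,\eta_2)).$$
Decompose $\kappa\boxtimes\overline\pi$ by isometries $v_s\in\Mor(\chi_s,\kappa\boxtimes\overline\pi)$ with orthogonal ranges. They satisfy $(Q_\kappa\otimes Q_{\overline\pi})v_s=v_sQ_{\chi_s}$. By \eqref{orth}, the subspaces spanned by $[v_s\Hs_{\chi_s},v_t\Hs_{\chi_t}]$ are mutually orthogonal. Since $M[v_s\xi,v_t\eta]=\delta_{st}\Lambda(U_{\chi_s}(\xi,\eta))$, the map $M$ vanishes on those with $s\neq t$. On those with $s=t$, it is $(d_\kappa d_\pi/d_{\chi_s})^{1/2}$ times a unitary onto $\Lambda(\OO_{\chi_s})$. By Frobenius reciprocity,
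\begin{equation}\label{MM}
M_\kappa M_\kappa^*=\sum_\chi N^\kappa_{\chi\pi}\frac{d_\kappa d_\pi}{d_\chi}\,p_\chi .
\end{equation}
Summing over $\kappa$ shows that $M$ is bounded, with $MM^*=d_\pi^2$.

We have $M(a\otimes1)=aM$ for $a\in C_r(\G)$. Also $(M\otimes1)Z_{13}Z_{23}=Z(M\otimes1)$, because the $\KK$-action on $\OO(\G)$ is multiplicative. Hence
$$\Psi_\pi:\Roe(\wG)\to\Roe(\wG):x\mapsto d_\pi^{-2}M(x\otimes1)M^*$$
is a $\KK$-equivariant ucp map that fixes $C_r(\G)$ pointwise. By \eqref{MM}, it acts on the fixed points \eqref{fixed} by $(\Psi_\pi f)(\chi)=(L_\chi f)(\pi)$.

Let $\mu$ be an invariant state, and choose finitely supported probability measures $\mu_i$ on $\Irr(\G)$ converging weak$^*$ to $\mu$. Let $\Psi:\Roe(\wG)\to B(L^2(\G))$ be a cluster point of the maps $\sum_\pi\mu_i(\pi)\Psi_\pi$ for pointwise $\sigma$-weak convergence. On the algebraic core, the equivariance identity involves only finite sums, so it passes to the limit. Thus $\Psi$ is a $\KK$-equivariant ucp map from $\Roe(\wG)$ to itself that fixes $C_r(\G)$. It sends fixed points to scalars, because $(\Psi f)(\chi)=\mu(L_\chi f)=\mu(f)$.

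With $j$ and $r$ as in Lemma \ref{envelope}, rigidity gives $r\circ\Psi\circ j=\id$. So every $\KK$-fixed point of $\NN$ is a scalar.
\end{proof}

For ergodic actions, injectivity implies nuclearity without any exactness assumption. To see this, we use the following theorem of De Commer and De Ro. It combines \cite[Theorem 3.1]{DD25} with the characterisation of equivariant weak containment in \cite{DD24}.

\begin{thm}[\cite{DD24,DD25}]\label{DD}
Let a compact quantum group $\HH$ act on a unital inclusion $\mathcal{M}\subseteq\mathcal{P}$ of $\sigma$-finite von Neumann algebras. Assume there is an equivariant conditional expectation $\mathcal{P}\to\mathcal{M}$, not necessarily normal. Let $U_{\mathcal M}$ and $U_{\mathcal P}$ be the canonical implementations on $L^2(\mathcal{M})$ and $L^2(\mathcal{P})^{\oplus\infty}$. Let $\beta(y)=U_{\mathcal P}(y\otimes1)U_{\mathcal M}^*$ be the induced coaction on the bounded right $\mathcal{M}$-linear maps $L^2(\mathcal{M})\to L^2(\mathcal{P})^{\oplus\infty}$. Then there is a net of such maps $y_i$ with $\|y_i\|\le1$ and
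$$(y_i^*a\otimes1)\beta(y_i)\to a\otimes1\quad\sigma\text{-weakly, for all }a\in\mathcal{M}.$$
\end{thm}

The next proposition is close to the results on coamenability of ergodic actions in \cite[Section 6]{DR26}.

\begin{prop}\label{ergodic nuclear}
Let $\HH$ be a compact quantum group with $\Irr(\HH)$ countable. Every ergodic $\HH$-$C^*$-injective $\HH$-$C^*$-algebra $D$ is nuclear.
\end{prop}
\begin{proof}
The spectral subspaces $D_\pi$ are finite-dimensional \cite{Bo95}. Represent $D$ on the GNS-space $\Hs$ of its faithful invariant state, which is separable. Let $U$ be the implementing representation, $\alpha=\Ad U$ the action on $B(\Hs)$, and $\mathcal{M}=D''$. The spectral projections are normal, so $\mathcal{M}_\pi=D_\pi$ for all $\pi$. By injectivity, there is an equivariant conditional expectation $\mathcal{E}:\RR(B(\Hs),\Ad U)\to D$.

We first extend $\mathcal{E}$ to $B(\Hs)$. The functionals $\varphi_\HH(\,\cdot\,g)$ with $g\in\OO(\HH)$ are dense in $\mathscr{L}^\infty(\HH)_*$. So for $x\in B(\Hs)$, all normal slices $(\id\otimes\omega)(\alpha(x))$ lie in $\RR(B(\Hs),\Ad U)$, and they lie in $D$ if $x\in\mathcal{M}$. We can therefore form $w=(\mathcal{E}\ovot\id)(\alpha(x))\in\mathcal{M}\ovot\mathscr{L}^\infty(\HH)$. Equivariance of $\mathcal{E}$ gives $(\alpha\ovot\id)(w)=(\id\ovot\Delta)(w)$, which implies $w\in\alpha(\mathcal{M})$ by \cite[Theorem 2.7]{Va01}. The map $x\mapsto\alpha^{-1}(w)$ is an equivariant conditional expectation $B(\Hs)\to\mathcal{M}$.

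Apply Theorem \ref{DD} with $\mathcal{P}=B(\Hs)$. Taking $a=1$ shows that $\beta(y_i)-y_i\otimes1\to0$ strongly. The contractions $z_i=(\id\otimes\varphi_\HH)(\beta(y_i))$ are right $\mathcal{M}$-linear, intertwine $U_{\mathcal M}$ with $U_{\mathcal P}$, and satisfy $z_i-y_i\to0$ strongly. Hence
$$\Phi_i:B(\Hs)\to\mathcal{M}:x\mapsto z_i^*xz_i$$
is a normal equivariant completely positive contraction. Since $y_i^*az_i\to a$ weakly, also $\Phi_i(a)\to a$ weakly for $a\in\mathcal{M}$.

For finite $F\subseteq\Irr(\HH)$, let $e_F$ be the finite rank projection onto the sum of the corresponding isotypic subspaces of $\Hs$. The matrix algebra $B(e_F\Hs)$ is a subcomodule of the algebraic core, so $\Phi_i$ maps it into $D$. The equivariant completely positive contractions $a\mapsto\Phi_i(e_Fae_F)$ thus map $D$ to $D$ and factor through matrix algebras. Letting first $F$ and then $i$ tend to infinity, they converge pointwise weakly to the identity. They preserve the finite-dimensional spaces $D_\pi$, so the convergence holds in norm on $D_{\alg}$. Therefore $D$ is nuclear.
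\end{proof}

\begin{thm}\label{fusion}
If $\Irr(\G)$ is countable and the fusion rules of $\G$ are weakly amenable, then $C_r(\G)$ is exact. In particular, $C_r(\G)$ is exact for every compact quantum group with commutative fusion rules.
\end{thm}
\begin{proof}
By Lemma \ref{ergodic} and Proposition \ref{ergodic nuclear}, applied to $\KK$, the algebra $\NN$ is nuclear. So its subalgebra $C_r(\G)$ is exact.

If the fusion rules are commutative, then $C_r(\G)$ is the closure of the directed union of the subalgebras generated by the coefficients of countably many representations. Each of these is the reduced $C^*$-algebra of a compact quantum group with countable commutative fusion rules. They are exact by the first part, and hence so is $C_r(\G)$.
\end{proof}

\begin{rem}
Two questions are not settled here. We do not know whether exactness of $C_r(\G)$ depends only on the fusion rules. We also do not know whether nuclearity of $C_r(\G)$ forces $B_\G=\mathbb{C}$ when $\G$ is not of Kac type. By Theorem \ref{main} and Proposition \ref{nuclear}(2), a positive answer would show that nuclearity of $C_r(\G)$ implies coamenability of $\G$.\Di
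\end{rem}

\end{document}
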